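\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{\C{\mathbb P}}
\newcommand{\T}{{\mathbf T}^m}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PR}{{\mathbf P}}
\newcommand{\poly}{{\operatorname{Poly}}}
\newcommand{\vol}{{\operatorname{Vol}}}
\newcommand{\dist}{{\operatorname{dist}}}
\newcommand{\FS}{{\operatorname{FS}}}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{defin}{\medskip\noindent{\it Definition:\/} }{\medskip}

\title{Zeros of random polynomial systems form a perturbed lattice}
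\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The simultaneous zeros of $m$ Gaussian polynomials of degree $N$ in $m$ variables are known to become equidistributed. We show that they can be matched one by one with the points of a fixed grid, so that a displacement of $r/\sqrt N$ has probability at most $C\exp(-cr^{2m+2})$. The exponent is optimal. The result holds for powers of any positive line bundle, and it has a version in every codimension. It follows that the bottleneck distance from the zeros to their expected distribution has exact order $N^{-1/2}(\log N)^{1/(2m+2)}$, and that the scaling limit of the zeros in $\C^m$ is a stationary perturbation of a lattice with optimal tails.

We also prove an estimate that needs no geometric hypotheses. On every projective variety, iterated gradient flow divides the volume equally among the points of a random linear section, and the distance travelled has an exponential tail that depends only on the dimension. For toric varieties, this assigns to each zero counted by the Bernstein-Kouchnirenko theorem its own share of the Newton polytope.
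\end{abstract}

\maketitle

\section{Introduction}

The theorems of B\'ezout and of Bernstein-Kouchnirenko say that the number of zeros of a polynomial system is a volume. For random systems of high degree, this equality localizes: the proportion of zeros in a fixed domain tends to the proportion of the volume that the domain carries \cite{SZ1,DS}. Shiffman and Zelditch \cite{SZ2} discovered that when the Newton polytope is prescribed, this volume lives on a {\it classically allowed region}. In this paper we ask how far the localization can be pushed. Can each individual zero be given its own unit of volume, lying next to it? We show that it can, and we find the exact order of the probability that the volume has to be fetched from far away.

For one function of one variable, this question was raised by Sodin and Tsirelson \cite{ST}. They proved that the zeros of the Gaussian entire function on $\C$ are a {\it perturbed lattice}, with displacement tails $\exp(-cr^2)$. A modification of their proof gives $\exp(-cr^4/\log r)$ \cite{NSV,NS}, and the problem of reaching $\exp(-cr^4)$ is posed in \cite[\S2.1]{NS}. Systems present two new features. Their zeros need not repel, and for $m\ge3$ they attract at short range \cite{BSZ2}. Moreover, their counting measure is a product of $m$ random currents, and one of the functions may be extremely small along the curve cut out by the others. Shiffman, Zelditch and Zrebiec, who found the order of the hole probability for hypersurfaces, left the point case as a question \cite[\S1]{SZZ}.

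\subsection{Statement of results}

Let $(L,h)$ be a positive Hermitian line bundle over a compact connected complex manifold $M$ of dimension $m$, and give $M$ the K\"ahler form $\pi c_1(L,h)$. Let $\{S_j\}$ be an $\mathcal L^2$-orthonormal basis of $H^0(M,L^N)$. A {\it random section} is $f=\sum a_jS_j$, where the $a_j$ are independent standard complex Gaussians. For $\mathcal O(1)\to\CP^m$ with the Fubini-Study metric, these are the $\mathrm{SU}(m+1)$ polynomials of degree $N$.

We write $dd^c=\frac i\pi\partial\bar\partial$, and we put
$$\om=\tfrac12dd^c\log\textstyle\sum_j|S_j|^2,\qquad V=\om^m,\qquad \rho(x,y)=\sqrt N\,\dist(x,y),$$
where $\om$ is computed in a local holomorphic frame. For independent random sections $f_1,\dots,f_k$, $1\le k\le m$, the volume measure of the common zero set is
$$\nu=Z_{f_1,\dots,f_k}\wedge\om^{m-k}.$$
Its expectation is $V$, and both measures have total mass $N^mc_1(L)^m$. When $k=m$, $\nu$ counts the zeros, and their density in the metric $\rho$ is of order one. A {\it coupling} of $V$ and $\nu$ is a measure on $M\times M$ with these two marginals.

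\begin{defin} A {\it grid of mesh $b$} is a family of points $x_a\in Q_a$, where the Borel sets $Q_a$ partition $M$, satisfy $V(Q_a)=1$, and have $\rho$-diameter at most $b$.
\end{defin}

Grids exist with $b$ independent of $N$ \cite{GL}. Unless we say otherwise, $N$ is sufficiently large and $c,C$ are positive constants depending only on $(M,L,h)$.

\subsubsection{Transportation to the zeros.} Our main result is:

\begin{theo}\label{main}
Let $1\le k\le m$. There is a random function $R:M\to[1,\infty)$, which is $\frac1{10}$-Lipschitz with respect to $\rho$, such that
\begin{equation}\label{tail}
\PR\{R(x)>r\}\le C\exp(-cr^{2m+2})\qquad\mbox{for all }x\in M,\ r\ge1,
\end{equation}
and such that almost surely:
\begin{enumerate}
\item[i)] $V$ and $\nu$ have a coupling supported in $\{(x,y):\rho(x,y)\le5R(x)\}$.
\item[ii)] If $k=m$, then $M$ is a disjoint union of Borel cells $\mathcal C_\zeta$, one for each zero $\zeta$, with $V(\mathcal C_\zeta)=1$ and $\rho(x,\zeta)\le5R(x)$ for all $x\in\mathcal C_\zeta$.
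\item[iii)] If $k=m$, then for every grid $\{x_a\}$ of mesh $b$ there is a bijection $x_a\mapsto\zeta_a$ onto the zero set with $\rho(x_a,\zeta_a)\le5R(x_a)+2b$.
\end{enumerate}
\end{theo}

The estimate holds at all scales. Taking $r$ of order $\sqrt N$, we see in particular that a fixed open set is free of simultaneous zeros with probability at most $C\exp(-cN^{m+1})$.

Let $W_\infty(V,\nu)$ be the {\it bottleneck distance}, that is, the least $\delta$ for which some coupling is supported in $\{\dist(x,y)\le\delta\}$.

\begin{cor}\label{bottleneck}
For $1\le k\le m$, with probability $1-O(N^{-2})$ we have
$$c\,\frac{(\log N)^{1/(2m+2)}}{\sqrt N}\le W_\infty(V,\nu)\le C\,\frac{(\log N)^{1/(2m+2)}}{\sqrt N}.$$
Hence, almost surely, these bounds hold for all large $N$.
\end{cor}

\subsubsection{The scaling limit.} The universal local model for the zeros \cite{BSZ1} is the common zero set $\mathcal Z\subset\C^m$ of the independent Gaussian entire functions
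$$F_j(w)=\sum_\al a_{j,\al}\frac{w^\al}{\sqrt{\al!}},\qquad1\le j\le m.$$
It is a stationary point process of intensity $m!/\pi^m$.

\begin{theo}\label{flat}
Let $\Gamma\subset\C^m$ be a lattice of covolume $\pi^m/m!$. There is a $\Gamma$-stationary family of random vectors $(\xi_\ga)_{\ga\in\Gamma}$ such that $\sum_\ga\delta_{\ga+\xi_\ga}$ is distributed as the counting measure of $\mathcal Z$, and
$$\PR\{|\xi_0|>r\}\le C\exp(-cr^{2m+2})\qquad(r\ge1).$$
Every representation of $\mathcal Z$ in this form satisfies $\PR\{|\xi_0|>r\}\ge\exp(-Cr^{2m+2})$ for $r\ge1$.
\end{theo}

\subsubsection{Arbitrary varieties.} When the Newton polytope is prescribed, the metric $\om$ degenerates in the forbidden region. Our next result allows any amount of degeneration. We give $\CP^n$ the Fubini-Study metric of diameter $\pi/2$, whose K\"ahler form is $\pi\om_\FS$.

Let $X\subset\CP^n$ be a reduced projective variety of pure dimension $m$, and let $f_1,\dots,f_m$ be independent standard Gaussian linear forms on $\C^{n+1}$. Starting from $x\in X$, follow the downward gradient flow of $\log(|f_1(z)|/\|z\|)$ on $X$ until $f_1$ vanishes. Then follow the corresponding flow for $f_2$ on $X\cap\{f_1=0\}$, and so on. Let $T(x)$ be the final point, and let $\ell(x)$ be the total length of the path.

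\begin{theo}\label{universal}
Put $V=\om_\FS^m|_X$. Almost surely, $T$ is defined $V$-almost everywhere, and $V(T^{-1}(\zeta))=1$ for each common zero $\zeta\in X$. Furthermore,
$$\E\,V\{x:\ell(x)>r\sqrt m\}\le2e^{-cr}\deg X\qquad(r>0),$$
where $c>0$ is an absolute constant.
\end{theo}

\subsubsection{Prescribed Newton polytope.} Let $A\subset\Z^m$ be a finite set whose differences generate $\Z^m$, and let $Q$ be its convex hull. Consider $m$ independent polynomials $\sum_{\al\in A}a_\al\sqrt{w_\al}\,z^\al$ with arbitrary variances $w_\al>0$. They are Gaussian linear forms on the closure $X$ of the image of the embedding $z\mapsto[\sqrt{w_\al}z^\al]$ of $(\C^*)^m$. Almost surely, all of their common zeros on $X$ lie in $(\C^*)^m$. The moment map is
\begin{equation}\label{moment}
\mu_A(z)=\frac{\sum_\al\al\,w_\al|z^\al|^2}{\sum_\al w_\al|z^\al|^2}.
\end{equation}
The map $(\mu_A,\arg)$ identifies $(\C^*)^m$ with $Q^\circ\times\T$ and carries $V$ to $m!\,dx\,d\theta$, where $d\theta$ is Haar probability measure. Thus Theorem~\ref{universal} cuts $Q\times\T$ into $m!\vol(Q)$ cells, one for each zero, each having the volume of a unit simplex. The tail bound does not depend on the support or on the variances.

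The conditional ensemble $\poly(NP)$ of \cite{SZ2} is the case $A=NP\cap\Z^m$, $w_\al=\binom{Np}\al$. Here $\Si$ is the unit simplex, and $P\subset p\Si$ is a convex integral polytope with nonempty interior. We write $\mu_{NP}$ for \eqref{moment} in this case. The allowed region is $\acal_P=\mu^{-1}(\frac1pP^\circ)$, where $\mu$ is the moment map of $\CP^m$. On $\acal_P$ we have $\frac1N\mu_{NP}\to p\mu$, by \cite[Theorem~4.1]{SZ2}.

\begin{theo}\label{newton}
For $m$ independent random polynomials in $\poly(NP)$, the following hold.
\begin{enumerate}
\item[i)] With constants depending only on $P$ and $p$,
$$\E\,\vol\big\{(x,\theta)\in NP\times\T:\ |x-\mu_{NP}(T(x,\theta))|>r\sqrt N\big\}\le Ce^{-cr}N^m.$$
\item[ii)] Let $K\subset\acal_P$ be compact, and choose grids of $(Np)^m$ points in $\CP^m$ of bounded mesh. With probability tending to $1$, there is a one-to-one pairing of some grid points with some zeros, which includes all grid points and all zeros in $K$, and in which partners are at distance at most $CN^{-1/2}(\log N)^{1/(2m+2)}$.
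\end{enumerate}
\end{theo}

\subsection{Examples}

\subsubsection{Example 1: linear equations.} Let $X=\CP^m$. Each flow in Theorem~\ref{universal} runs along the shortest geodesic to a hyperplane in some $\CP^d$, whose typical length is of order $d^{-1/2}$. Summing over $d$, we see that the factor $\sqrt m$ is of the right order.

\subsubsection{Example 2: the square.} Let $P=[0,1]^2$ and $p=2$. There are $2N^2$ zeros, and $\acal_P=\{\,||z_1|^2-|z_2|^2|<1\}$ occupies half of $\CP^2$. By Theorem~\ref{newton}(ii), on compact subsets of $\acal_P$ the zeros reproduce a grid of $4N^2$ points of $\CP^2$, point for point, with error $O(N^{-1/2}(\log N)^{1/6})$.

\subsection{Methods of proof}

We write $\nu-V$ as $dd^c$ of a current whose size is bounded by a positive measure $\tau$. As in \cite{ST}, the marriage theorem turns bounds of the form $\tau(B(x,r))\le\ep r^{2m+2}$ into a coupling. The main task is to prove that such a bound fails with probability only $\exp(-cr^{2m+2})$.

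If $\tau$ is large, then one section is small on a large part of a measure determined by the other sections. We sample points from this part one at a time. Each new point costs a definite amount of probability, unless the earlier samples already force the section to be small there. The set where they do so is a sublevel set of the logarithm of a conditional variance, and this logarithm is $\om$-plurisubharmonic. The comparison principle bounds the size of the sublevel set by a Monge-Amp\`ere energy. By convexity, the energy is in turn bounded by the cost already paid. Hence the sampling can continue until the total cost is proportional to $\tau$. We treat all degrees of smallness within a single sample, which avoids a logarithmic loss.

Theorem~\ref{universal} is independent of this argument. It rests on the fact that the gradient field has constant divergence on every complex subvariety.

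\subsection{Brief outline and remarks}

Section~\ref{s-back} collects the standard facts that we use. Section~\ref{s-small} contains the sampling argument and the estimate for $\tau$. Theorems~\ref{main} and \ref{flat} and Corollary~\ref{bottleneck} are proved in Section~\ref{s-match}, and Theorems~\ref{universal} and \ref{newton} in Section~\ref{s-flow}.

\subsubsection{Related work.} The use of a variable radius and a partition of unity in \S\ref{s-hall} is due to Sodin and Tsirelson. They also proposed allocation by gradient flow, which was analyzed in the plane in \cite{NSV} and on the sphere in \cite{HPZ}. Our length estimate is in the spirit of the length and area principle of \cite{NSV}. For a smooth variety, a single step of the flow underlies Biran's decomposition \cite{Bi}, so the new content of Theorem~\ref{universal} is the uniform metric estimate. Allocations with optimal tails are known for Poisson points \cite{MT}, and related questions for other point processes are studied in \cite{LY,ESY}.

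\subsubsection{What is not proved.} We do not determine the best constant $c$ in \eqref{tail}. The matching in Theorem~\ref{flat} may use randomness beyond that of $\mathcal Z$. We do not know whether another allocation has better than exponential tails for all supports and variances.

\section{Background}\label{s-back}

\subsection{Szeg\H o kernels}

Until \S\ref{s-flow}, balls and derivatives on $M$ are taken with respect to $\rho$, and $D$ denotes the $\rho$-diameter of $M$. Let $e(z)$ be the unit column vector proportional to $(\overline{S_j(z)})_j$. It is defined up to a phase, which will not matter. For $f=\sum a_jS_j$ we put
$$u(z)=\log|e(z)^*a|,\qquad\mbox{so that}\qquad\om+dd^cu=Z_f.$$
For each $z$, the variable $e(z)^*a$ is a standard complex Gaussian.

By \cite{Ze}, the function $N^{-m}\sum|S_j|_h^2$ equals a positive constant plus $O(1/N)$ in the $\mathcal C^2$ norm of the fixed metric. Thus $\om=Nc_1(L,h)+O(1)$, and
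\begin{equation}\label{carleson}
\int_M|e(z)^*a|^2\,dV(z)\le C\|a\|^2\qquad\mbox{for all vectors }a.
\end{equation}
Also $V(B(x,s))\le Cs^{2m}$ for all $s>0$, and $V(B(x,s))\ge cs^{2m}$ for $s\le D$. For every $x$ and $s>0$ there is a smooth {\it cutoff} $0\le\chi\le1$ that equals $1$ on $B(x,s)$, has compact support in $B(x,2s)$, and satisfies $|\nabla\chi|\le C/s$ and $|\nabla^2\chi|\le C/s^2$.

The sub-mean value inequality gives $\sup_{B(x,1)}e^{2u}\le C\int_{B(x,2)}e^{2u}dV$. Since $\E\exp(\frac12e^{2u(z)})=2$, Jensen's inequality yields
\begin{equation}\label{sup}
\PR\Big\{\sup_{B(x,1)}u>\la\Big\}\le2\exp(-ce^{2\la}).
\end{equation}

The off-diagonal asymptotics are needed only for our lower bounds. By \cite[Propositions~2.6--2.7]{SZ3},
\begin{equation}\label{offdiag}
|e(z)^*e(x)|=\begin{cases}(1+o(1))\,e^{-\rho(x,z)^2/2}&\mbox{uniformly for }\rho(x,z)\le\sqrt{\log N},\\ O(N^{-\infty})&\mbox{uniformly for }\rho(x,z)\ge\log N.\end{cases}
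\end{equation}

\subsection{Monge-Amp\`ere measures}

Write $\om_v=\om+dd^cv$. A continuous function $v$ is {\it $\om$-psh} if $\om_v\ge0$. For such functions, the products $\om_{v_1}\wedge\dots\wedge\om_{v_j}$ are closed positive currents \cite{BT}, and $\int_M\om_v^m=V(M)$. The {\it comparison principle} \cite{BT,Ko} states that
\begin{equation}\label{comparison}
\int_{\{\psi<w\}}\om_w^m\le\int_{\{\psi<w\}}\om_\psi^m
\end{equation}
for continuous $\om$-psh functions $\psi$ and $w$.

For smooth $\psi$, the {\it energy} is $\ecal(\psi)=\sum_{j=0}^m\int_M\psi\,\om_\psi^j\wedge\om^{m-j}$. Its derivative in the direction $\dot\psi$ is $(m+1)\int\dot\psi\,\om_\psi^m$. For a smooth family $\psi_t$, $t\in\C$, the form $dd^c_t\ecal(\psi_t)$ is the fiber integral of $(\om+dd^c_{t,z}\psi)^{m+1}$; see \cite[\S4]{BB}.

\section{Small values of a random section}\label{s-small}

\subsection{Two deterministic estimates}

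For a Hermitian matrix $0<H\le I$, we put
$$\psi_H(z)=\tfrac12\log\big(e(z)^*He(z)\big).$$
This function is smooth, nonpositive and $\om$-psh. The following lemma uses the familiar convexity of the energy along Bergman geodesics \cite{Do}.

\begin{lem}\label{energy}
We have $\int_M|\psi_H|\,\om_{\psi_H}^m\le C\log\det H^{-1}$.
\end{lem}

\begin{proof}
After a unitary change of basis, $H$ is diagonal with entries $e^{-2b_j}$, $b_j\ge0$. The function $\psi_t=\frac12\log\sum_j|e^{-tb_j}e_j(z)|^2$ is $\om$-psh on $\C\times M$ and depends on $t$ only through its real part. Hence $\ecal(\psi_t)$ is convex in real $t$, and it vanishes at $t=0$. All the terms in $\ecal(\psi_1)$ are nonpositive. Therefore, by \eqref{carleson},
$$\int\psi_H\,\om_{\psi_H}^m\ge\ecal(\psi_1)\ge\frac d{dt}\ecal(\psi_t)\Big|_{t=0}=-(m+1)\sum_jb_j\int|e_j|^2dV\ge-C\sum_jb_j.\qedhere$$
\end{proof}

\begin{lem}\label{capacity}
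There are constants $\kappa\ge1$ and $C_0$ with the following property. Let $\la\ge1$ and $s=\kappa\sqrt\la$. Let $v_1,\dots,v_m$ be continuous $\om$-psh functions with $-2\la\le v_i\le\la$ on $B(x,2s)$. Then the restriction $\sigma$ of $\om_{v_1}\wedge\dots\wedge\om_{v_m}$ to $B(x,s)$ satisfies
\begin{equation}\label{moderate}
\sigma(M)\le C_0\la^m,\qquad\sigma\{\psi<-\la/2\}\le C_0\int_{\{\psi<-\la/4\}}\om_\psi^m
\end{equation}
for every smooth $\om$-psh function $\psi$.
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff for $B(x,s)$. If $\kappa$ is large enough, then $6\la\,dd^c\chi\ge-\om$. On $B(x,2s)$ put
$$\tilde v_i=\max\big\{\tfrac12v_i+3\la(\chi-1),\,-2\la\big\}.$$
The first entry is $\om$-psh, and it is less than $-2\la$ where $\chi=0$. Thus $\tilde v_i$ extends by the constant $-2\la$ to an $\om$-psh function on $M$. It satisfies $|\tilde v_i|\le2\la$, and $\tilde v_i=v_i/2$ on $B(x,s)$.

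Let $w=\frac1{16m}\sum\tilde v_i$. Then $w$ is $\om$-psh and $|w|\le\la/8$. On $B(x,s)$ we have $\om_w=\frac{31}{32}\om+\frac1{32m}\sum\om_{v_i}$, so that $\sigma\le C\om_w^m$. Since $w$ is constant off the support of $\chi$, and $\om_w^m$ has the same total mass as $V$, we have
$$\int_{B(x,2s)}\om_w^m=V(B(x,2s))\le C\la^m.$$
This proves the first inequality. The second follows from \eqref{comparison} and the inclusions
$$\{\psi<-\la/2\}\subset\{\psi<w-3\la/8\}\subset\{\psi<-\la/4\}.\qedhere$$
\end{proof}

\subsection{The sampling argument}

\begin{prop}\label{deep}
Let $\Lambda\subset\{1,2,4,\dots\}$, and for each $\la\in\Lambda$ let $\sigma_\la$ be a nonrandom positive measure satisfying \eqref{moderate}. Then for a random section $f$,
$$\PR\Big\{\sum_{\la\in\Lambda}\la\,\sigma_\la\{u<-\la\}\ge t\Big\}\le e^{-ct}\qquad\mbox{for }t\ge C.$$
\end{prop}

\begin{proof}
Give $M\times\Lambda$ the measure $\vartheta=\sum_\la\la\,\sigma_\la\otimes\delta_\la$, and put
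$$\Omega_f=\{(z,\la):u(z)<-\la\}.$$
We must bound the probability that $\vartheta(\Omega_f)\ge t$. To a sequence of points $(z_i,\la_i)\in M\times\Lambda$, $1\le i\le n$, we attach
$$G_n=I+\sum_{i\le n}e^{2\la_i}e(z_i)e(z_i)^*,\qquad\psi_n=\psi_{G_n^{-1}},\qquad s_n=\sum_{i\le n}\la_i.$$
The formula for the determinant of a rank one perturbation gives
\begin{equation}\label{det}
\det G_n/\det G_{n-1}=1+\exp\big(2\la_n+2\psi_{n-1}(z_n)\big).
\end{equation}

Call the sequence {\it admissible} if $\psi_{i-1}(z_i)\ge-\la_i/2$ for all $i\le n$. This notion does not involve $f$. For an admissible sequence, \eqref{det} gives $\det G_n\ge e^{s_n}$. Hence
\begin{equation}\label{cost}
\PR\{\mbox{all }(z_i,\la_i)\in\Omega_f\}\le e^n\,\E\exp\Big(-\sum_{i\le n}e^{2\la_i}|e(z_i)^*a|^2\Big)=\frac{e^n}{\det G_n}\le e^{n-s_n}.
\end{equation}

Next we bound the set of inadmissible continuations of a sequence. Since $\psi_i\le0$ and $\la_i\ge1$, \eqref{det} also gives $\log\det G_n\le3s_n$. By \eqref{moderate} and Lemma~\ref{energy},
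\begin{equation}\label{blocked}
\vartheta\{(z,\la):\psi_n(z)<-\la/2\}\le C_0\int\sum_{\la<4|\psi_n|}\la\ \om_{\psi_n}^m\le8C_0\int|\psi_n|\,\om_{\psi_n}^m\le C_1s_n.
\end{equation}

Put $b=t/(2C_1)$, and call an admissible sequence {\it complete} if $s_{n-1}<b\le s_n$. Suppose that $\vartheta(\Omega_f)\ge t$. By \eqref{blocked}, every admissible sequence with $s_n<b$ has a set of admissible continuations in $\Omega_f$ of measure at least $t/2$. Complete sequences have length at most $b+1$. Downward induction on the length, ending at the empty sequence, therefore gives
$$\sum_{n\ge1}(2/t)^n\,\vartheta^{\otimes n}\{\mbox{complete sequences in }\Omega_f^n\}\ge1.$$
We now take expectations and use \eqref{cost}, together with the bound $e^{-s_n}\le e^{-b/2}e^{-s_n/2}$ for complete sequences. This yields
$$\PR\{\vartheta(\Omega_f)\ge t\}\le e^{-b/2}\sum_{n\ge1}\Big(\frac{2e}t\int e^{-\la/2}\,d\vartheta\Big)^n.$$
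The integral is at most $C_0\sum_\la\la^{m+1}e^{-\la/2}\le C$. So the series is at most $1$ when $t$ is large.
\end{proof}

\subsection{A potential for the zeros}

Let $u_i$ be the function attached to $f_i$. Put $v_{i,0}=0$ and $v_{i,j}=\max\{u_i,-2^j\}$ for $j\ge1$. These are continuous $\om$-psh functions. Let
$$\nu_j=\om_{v_{1,j}}\wedge\dots\wedge\om_{v_{k,j}}\wedge\om^{m-k},\qquad
\Theta_{i,j}=\bigwedge_{l<i}\om_{v_{l,j+1}}\wedge\bigwedge_{l>i}\om_{v_{l,j}}\wedge\om^{m-k}.$$
Then $\nu_0=V$ and
$$\nu_{j+1}-\nu_j=\sum_{i=1}^kdd^c\big[(v_{i,j+1}-v_{i,j})\Theta_{i,j}\big].$$
By Bertini's theorem, the divisors of the $f_i$ almost surely meet transversally. In that case $\nu_j\to\nu$ weakly, since wedge products are continuous along decreasing sequences when the polar sets intersect properly \cite[Chapter~III, \S4]{De}. Consequently, for every smooth function $\chi$,
\begin{equation}\label{potential}
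\Big|\int\chi\,d(\nu-V)\Big|\le C\int|\nabla^2\chi|\,d\tau,\qquad\tau:=\sum_{i=1}^k\sum_{j\ge0}|v_{i,j+1}-v_{i,j}|\,\Theta_{i,j}\wedge\om.
\end{equation}

\begin{prop}\label{tau}
For every $\ep>0$ there are $c_\ep,C_\ep>0$, independent of $N$, such that
$$\PR\{\tau(B(x,s))>\ep s^{2m+2}\}\le C_\ep\exp(-c_\ep s^{2m+2})\qquad(x\in M,\ s\ge1).$$
\end{prop}

\begin{proof}
Let $\la_0=2^{j_0}$ be large, and let $B=B(y,\sqrt{\la_0})$. We first show that
\begin{equation}\label{oneball}
\PR\{\tau(B)>C\la_0^{m+1}\}\le C\exp(-c\la_0^{m+1}).
\end{equation}
Let $E_l$ be the event that $u_l\le\la$ on $B(y,2\kappa\sqrt\la)$ for every $\la=2^j\ge\la_0$. By \eqref{sup}, its complement has probability at most
$$\sum_\la C\la^m\exp(-ce^{2\la})\le C\exp(-\la_0^{m+1}).$$

Suppose that all the $E_l$ occur. For $j<j_0$, Lemma~\ref{capacity} with $\la=\la_0$ shows that $\Theta_{i,j}\wedge\om$ has mass at most $C_0\la_0^m$ on $B$. Also $\sum_{j<j_0}\sup_B|v_{i,j+1}-v_{i,j}|\le2\la_0$. So these terms contribute at most $C\la_0^{m+1}$ to $\tau(B)$.

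For $j\ge j_0$ and $\la=2^j$, the function $|v_{i,j+1}-v_{i,j}|$ is at most $\la$, and it vanishes outside $\{u_i<-\la\}$. Fix $i$, and condition on sections $f_l$, $l\ne i$, for which the events $E_l$ occur. The measures $\sigma_\la=(\Theta_{i,j}\wedge\om)|_B$ do not depend on $f_i$, and they satisfy \eqref{moderate} by Lemma~\ref{capacity}. Proposition~\ref{deep} with $t=\la_0^{m+1}$ now gives \eqref{oneball}.

Finally, choose $\la_0\in[\delta s^2,2\delta s^2)$, where $\delta>0$ is small. We may assume that $s$ is large in terms of $\delta$. The ball $B(x,s)$ is covered by $C(s^2/\la_0)^m$ balls of radius $\sqrt{\la_0}$. By \eqref{oneball}, we have $\tau(B(x,s))\le C\delta s^{2m+2}$ outside an event of probability $C\delta^{-m}\exp(-c(\delta s^2)^{m+1})$. It remains to take $\delta$ with $C\delta\le\ep$.
\end{proof}

\section{Matching the zeros: proofs of Theorems \ref{main} and \ref{flat}}\label{s-match}

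\subsection{Proof of Theorem \ref{main}}\label{s-hall}

Let $\ep>0$ be a small constant, to be fixed below. Call a pair $(y,s)$ {\it bad} if $s\in\{1,2,4,\dots\}$, $s\le D$, and $\tau(B(y,s))>\ep s^{2m+2}$. Define
$$R(x)=\max\Big\{1,\ \sup_{(y,s)\ \rm bad}\big(s-\tfrac1{10}\rho(x,y)\big)\Big\}.$$
This function is $\frac1{10}$-Lipschitz. If $R(x)>r\ge1$, then $\tau(B(x,11s))>\ep s^{2m+2}$ for some dyadic $s>r$. Summing the bounds of Proposition~\ref{tau} over $s$, we obtain \eqref{tail}.

We turn to (i). If $R\ge D/2$ at some point, then $5R\ge D$ everywhere, and any coupling will do. So assume that $R<D/2$. If $s$ is the power of $2$ in $(R(x),2R(x)]$, then $(x,s)$ is not bad. Hence
\begin{equation}\label{good}
\tau(B(x,R(x)))\le\ep\,(2R(x))^{2m+2}\qquad\mbox{for all }x.
\end{equation}

Choose a maximal family of points $x_i$ for which the balls $B(x_i,R_i/10)$ are disjoint, where $R_i=R(x_i)$. By the Lipschitz bound, the balls $B(x_i,R_i/4)$ cover $M$. Put $B_i=B(x_i,R_i)$, and write $i\sim j$ if $B_i\cap B_j\ne\emptyset$. In that case $R_j\le\frac{11}9R_i$, so a comparison of volumes shows that each index has boundedly many neighbors. Dividing the cutoffs of the balls $B(x_i,R_i/2)$ by their sum, we obtain a partition of unity $\{\chi_i\}$ with
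$$\operatorname{supp}\chi_i\subset B_i,\qquad|\nabla^2\chi_i|\le CR_i^{-2},\qquad V(\chi_i):=\int\chi_i\,dV\ge cR_i^{2m}.$$

For a set $J$ of indices, let $J^+\supset J$ be the set of their neighbors, and let $\chi_J=\sum_{i\in J}\chi_i$. On $\bigcup_{i\in J}B_i$ we have $\chi_J=1-\chi_{J^+\setminus J}$. Therefore $|\nabla^2\chi_J|\le\sum_{j\in J^+\setminus J}|\nabla^2\chi_j|$ on all of $M$. By \eqref{potential} and \eqref{good},
$$\nu(\chi_J)\le V(\chi_J)+C\ep\sum_{j\in J^+\setminus J}V(\chi_j).$$
The constant $C$ here does not depend on $\ep$, and we fix $\ep=1/C$. Then $\nu(\chi_J)\le V(\chi_{J^+})$ for every $J$.

Since $\nu(M)=V(M)$, the weighted marriage theorem (or the max-flow min-cut theorem) provides numbers $p_{ij}\ge0$, vanishing unless $i\sim j$, such that $\sum_jp_{ij}=V(\chi_i)$ and $\sum_ip_{ij}=\nu(\chi_j)$. Thus
$$\varpi=\sum_{p_{ij}>0}p_{ij}\,\frac{\chi_iV}{V(\chi_i)}\otimes\frac{\chi_j\nu}{\nu(\chi_j)}$$
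is a coupling of $V$ and $\nu$. If $x\in B_i$, $y\in B_j$ and $i\sim j$, then $\rho(x,y)\le\frac{40}9R_i$ and $R(x)\ge\frac9{10}R_i$. Hence $\rho(x,y)\le5R(x)$, which proves (i).

Now let $k=m$. The closed sets $\{x:\rho(x,\zeta)\le5R(x)\}$, indexed by the zeros, cover a set of full measure, and hence they cover $M$. Let $U$ be an atom of the finite algebra that they generate. Since $V$ has no point masses, we can split $U$ among the zeros whose sets contain it, giving to $\zeta$ a piece of measure $\varpi(U\times\{\zeta\})$. This proves (ii).

For (iii), the matrix $\varpi(Q_a\times\{\zeta\})$ is doubly stochastic, so its entries are positive along some bijection $a\mapsto\zeta_a$. For each $a$ there is then a point $x\in Q_a$ with $\rho(x,\zeta_a)\le5R(x)\le5R(x_a)+b/2$, and $\rho(x_a,x)\le b$.\qed

\subsection{Holes: proof of Corollary \ref{bottleneck}}

\begin{lem}\label{hole}
For $x\in M$ and $1\le r\le\sqrt{\log N}$,
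$$\PR\big\{e^u\ge\tfrac14e^{-r^2/2}\mbox{ on }B(x,r)\big\}\ge\exp(-Cr^{2m+2}).$$
\end{lem}

\begin{proof}
Write $a=\eta\,e(x)+a'$, where $a'\perp e(x)$ is independent of the standard Gaussian $\eta$. By \eqref{offdiag}, it suffices that $|\eta|\ge1$ and that $|e(z)^*a'|\le\frac14e^{-r^2/2}$ on $B(x,r)$.

Take holomorphic coordinates $w$ centered at $x$, orthonormal at $x$ for $\rho$ and obtained by rescaling a fixed chart. Then $B(x,r)$ lies in the polydisc of radius $2r$. Choose a frame of $L$ whose norm equals $1$ at $x$ and has a critical point there. On the polydisc of radius $16r$, we then have $|e(z)^*a'|=e^{O(r^2)}|g(w)|$, where $g=\sum g_\al w^\al$ is a holomorphic Gaussian function with $\E|g|^2\le e^{Cr^2}$. Cauchy's formula gives
$$\E\,|(2r)^{|\al|}g_\al|^2\le e^{Cr^2}8^{-2|\al|}.$$
It is enough to require that the real and imaginary parts of each $(2r)^{|\al|}g_\al$ be at most $e^{-C'r^2}2^{-|\al|}$ in modulus, with $C'$ large.

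By \v Sid\'ak's inequality \cite{Si}, the probability of an intersection of symmetric slabs under a centered Gaussian measure is at least the product of their probabilities. In each of our slabs, the ratio of the threshold to the standard deviation is at least $e^{-Cr^2}4^{|\al|}$. For $C''$ large, this ratio exceeds $2^{|\al|}$ when $|\al|>C''r^2$, and the corresponding factors have product at least $c$. The remaining $O(r^{2m})$ factors are each at least $e^{-Cr^2}$.
\end{proof}

Put $r_N=(\log N)^{1/(2m+2)}$. Applying \eqref{tail} at the $O(N^m)$ points of a $1$-net, we see that $\max R\le Cr_N$ with probability $1-O(N^{-2})$. This is the upper bound of the corollary.

For the lower bound, let $r=cr_N$, with $c$ so small that the probability in Lemma~\ref{hole} is at least $2N^{-1/4}$. Choose at least $c'N^{m/2}$ disjoint balls $U_i=B(x_i,N^{1/4})$. We realize $f_1$ as the orthogonal projection of a white noise $W$ on $\mathcal L^2(M,L^N)$, and we let $f^{(i)}$ be the projection of $1_{U_i}W$. The sections $f^{(i)}$ are independent.

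We measure sections pointwise in the norm $|\cdot|_h/(\sum|S_j|_h^2)^{1/2}$. By \eqref{offdiag}, the variance of $f_1-f^{(i)}$ is $O(N^{-\infty})$ on $B(x_i,r+2)$. By the sub-mean value inequality, outside an event of probability $O(N^{-\infty})$ we have $|f_1-f^{(i)}|\le1/N$ on $B(x_i,r)$ for every $i$.

Hence the independent events $\{|f^{(i)}|\ge2/N\mbox{ on }B(x_i,r)\}$ each have probability at least $N^{-1/4}$. With probability $1-O(N^{-\infty})$, one of them occurs and $f_1$ has no zero in the corresponding ball. Then $\sqrt N\,W_\infty(V,\nu)\ge r/2$. The last assertion of the corollary follows from the Borel-Cantelli lemma.\qed

\subsection{Proof of Theorem \ref{flat}}

We apply Theorem~\ref{main} to $\mathrm{SU}(m+1)$ polynomials with $k=m$, in the coordinates $w=\sqrt Nz$. Locally uniformly, $\rho$ tends to the Euclidean distance, and $V$ tends to $V_\infty=\frac{m!}{\pi^m}dw$. The polynomials
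$$\sum_\al a_{j,\al}\textstyle\binom N\al^{1/2}N^{-|\al|/2}w^\al$$
almost surely converge locally uniformly to the $F_j$. The common zeros of the $F_j$ are almost surely nondegenerate, by Sard's theorem applied to the constant terms. So the zero measures converge vaguely to the counting measure of $\mathcal Z$.

By \eqref{tail} and the Lipschitz bound, the functions $R=R_N$ form a tight family. After passing to a subsequence and using Skorokhod's representation, we may assume that they also converge almost surely, locally uniformly. The limit $R$ is $\frac1{10}$-Lipschitz and satisfies \eqref{tail}.

The inequality $\rho(x,y)\le5R_N(x)$ implies $\rho(x,y)\le10R_N(y)$. Thus on the supports of our couplings, if either variable stays bounded then so does the other. Any vague limit of the couplings is therefore a coupling $\varpi$ of $V_\infty$ with the counting measure of $\mathcal Z$, supported in $\{|x-y|\le5R(x)\}$.

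Let $Q$ be a bounded fundamental domain for $\Gamma$. The matrix $\varpi((\ga+Q)\times\{\zeta\})$ is doubly stochastic and has finitely many nonzero entries in each row and column. The marriage theorem for locally finite graphs gives a bijection $\ga\mapsto\ga+\xi_\ga$ from $\Gamma$ onto $\mathcal Z$ with
\begin{equation}\label{bijection}
|\xi_\ga|\le5R(\ga)+C\qquad(\ga\in\Gamma).
\end{equation}
Such bijections form a compact set, so one of them can be selected measurably, as in \cite[\S6]{ST}.

To obtain stationarity, consider the closed set of all pairs $(R,\xi)$ for which $R\ge1$ is $\frac1{10}$-Lipschitz and \eqref{bijection} holds. On this set we have $|\xi_\ga|\le|\ga|/2+5R(0)+C$, so the measure $\sum\delta_{\ga+\xi_\ga}$ depends continuously on the pair. Average the law of our random pair over the $\Gamma$-translations in a large box. These averages are tight, because \eqref{tail} is uniform in $x$. Any limit is stationary and satisfies the same tail bound. It still represents $\mathcal Z$, since $\mathcal Z$ is stationary.

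Finally, the proof of Lemma~\ref{hole} applies to $F_1$ for every $r\ge1$. So $B(0,2r)$ contains no point of $\mathcal Z$ with probability at least $\exp(-Cr^{2m+2})$. On this event, $|\xi_0|>r$.\qed

\section{Gradient flows: proofs of Theorems \ref{universal} and \ref{newton}}\label{s-flow}

\subsection{A single hyperplane section}

Let $Y\subset\CP^n$ be reduced of pure dimension $d\ge1$, and put $V_Y=\om_\FS^d|_Y$. Let $f$ be a standard Gaussian linear form, and let $u=\log(|f(z)|/\|z\|)$. Almost surely, $Y'=Y\cap\{f=0\}$ has pure dimension $d-1$ and multiplicity one.

\begin{prop}\label{step}
Almost surely, the downward gradient curve of $u|_Y$ from $V_Y$-almost every $x$ has finite length $\ell_Y(x)$ and ends at a point $T_Y(x)\in Y'$. Moreover, $(T_Y)_*V_Y=V_{Y'}$. With an absolute constant $c>0$,
$$\E\int_Y\exp(c\sqrt d\,\ell_Y)\,dV_Y\le2\deg Y.$$
\end{prop}

\begin{proof}
On the regular part of $Y$ we have $dd^c\varphi\wedge\om_\FS^{d-1}=\frac1{2d}(\Delta\varphi)V_Y$. Hence $\Delta u=-2d$ on $Y_{\rm reg}\setminus Y'$, and the vector field $v=-\frac1{2d}\nabla u$ satisfies
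\begin{equation}\label{div}
\operatorname{div}v=1,\qquad du(v)=-2d\,|v|^2.
\end{equation}
Thus its flow $\phi_t$ multiplies volume by $e^t$.

We first check that almost no trajectory, in either time direction, tends to a point of $Y_{\rm sing}\setminus Y'$ in finite time. Let $Y_\delta$ be the set of points of $Y$ within ambient distance $\delta$ of $Y_{\rm sing}$. It is covered by $O(\delta^{2-2d})$ balls of radius $2\delta$, each of $V_Y$-measure $O(\delta^{2d})$. So $V_Y(Y_\delta)=O(\delta^2)$. Fix $t_0$ and $\la$, and note that $|v|$ is bounded on $\{u>-\la\}$. A trajectory in this set that starts outside $Y_\delta$ and reaches $Y_{\rm sing}$ within time $t_0$ spends time at least $c\delta$ in $Y_\delta$. By Fubini's theorem, the starting points of such trajectories have measure $O(t_0e^{t_0}V_Y(Y_\delta)/\delta)=O(\delta)$. Letting $\delta\to0$ proves the claim.

The backward flow increases $u$. It therefore exists for all time from almost every point. Let $t(x)$ be the forward lifetime of $x$. Then $\phi_t$ maps $\{t(x)>t\}$ onto a set of full measure, and it carries the restriction of $V_Y$ to $e^{-t}V_Y$. Thus, for measurable $g\ge0$,
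\begin{equation}\label{occupation}
V_Y\{t(x)>t\}=e^{-t}\deg Y,\qquad\int_Y\int_0^{t(x)}g(\phi_tx)\,dt\,dV_Y=\int_Yg\,dV_Y.
\end{equation}
In particular, almost every lifetime is finite. By the preceding paragraph, $u\to-\infty$ along almost every forward trajectory.

For $j\in\Z$, let $t_j(x)$ be the time that the forward trajectory spends in $\{j\le u<j+1\}$. By \eqref{div} and the Cauchy-Schwarz inequality, this part of the trajectory has length at most $\sqrt{t_j/(2d)}$. Hence, for $r\ge1$,
\begin{equation}\label{length}
\sqrt{2d}\,\ell_Y(x)\le\sqrt{(2r+1)\,t(x)}+\sum_{|j|>r}\sqrt{t_j(x)}.
\end{equation}
Now let $x$ be distributed according to $V_Y/\deg Y$, independently of $f$. At each fixed point, $e^u$ is the modulus of a standard Gaussian. So by \eqref{occupation}, the mean of $t_j$ is at most $Ce^{-2|j|}$, with $C$ absolute. The last sum in \eqref{length} therefore has mean at most $Ce^{-r}$, while $t(x)>r$ with probability $e^{-r}$. Thus $\sqrt{2d}\,\ell_Y>3r$ with probability at most $Ce^{-r}$. This gives the exponential moment. It also shows that almost every trajectory converges to a point of $Y'$.

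It remains to identify $(T_Y)_*V_Y$. By \eqref{occupation}, $\int|v|\,dV_Y=\int\ell_Y\,dV_Y$, which is almost surely finite. For a smooth function $\varphi$ on $\CP^n$, we then have
$$\int_Y(\varphi\circ T_Y-\varphi)\,dV_Y=\int_Yd\varphi(v)\,dV_Y=\int_Yu\,dd^c\varphi\wedge\om_\FS^{d-1}=\int\varphi\,dV_{Y'}-\int\varphi\,dV_Y.$$
The first equality is \eqref{occupation}. For the second, apply Stokes' theorem on $Y$ to the smooth function $\frac12\log(e^{2u}+\delta)$, whose gradient is dominated by $|\nabla u|$, and let $\delta\to0$. The third is the Poincar\'e-Lelong formula.
\end{proof}

\subsection{Proof of Theorem \ref{universal}}

We apply Proposition~\ref{step} to $Y=X\cap\{f_1=\dots=f_{m-d}=0\}$ for $d=m,\dots,1$, conditioning each time on the forms already used. Each step carries the volume measure of one variety to that of the next. Hence $T_*V$ is the counting measure of the zeros.

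For the same reason, the length $\ell_d(x)$ of the step taken in dimension $d$ satisfies $\E\int_X\exp(c\sqrt d\,\ell_d)\,dV\le2\deg X$. Since $\sum_{d\le m}d^{-1/2}\le2\sqrt m$, convexity of the exponential gives
$$\E\int_X\exp\big(c\ell/(2\sqrt m)\big)\,dV\le2\deg X.$$
Markov's inequality completes the proof.\qed

\subsection{Proof of Theorem \ref{newton}}

For $z\in(\C^*)^m$, give $NP\cap\Z^m$ the probability measure proportional to $\binom{Np}\al|z^\al|^2$. Its mean is $\mu_{NP}(z)$. We bound its variance by a decomposition borrowed from integer programming \cite{CGST}.

\begin{lem}\label{variance}
The mean of $|\al-\mu_{NP}(z)|^2$ is at most $CN$, uniformly in $z\in(\C^*)^m$.
\end{lem}

\begin{proof}
For $x\in NP$, put $x_0=Np-\sum_{j\ge1}x_j$ and
$$W(x)=\sum_{j=1}^mx_j\log|z_j|^2-\sum_{j=0}^m\log\Gamma(x_j+1).$$
Our measure is proportional to $e^{W(\al)}$. Let $y$ maximize $W$ on $NP$.

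The hyperplanes through $0$ that are parallel to the facets of $P$ and of $\Si$ cut $\R^m$ into finitely many pointed rational cones. Let $\mathcal G$ be the finite set of primitive generators of their edges. Write $\al-y$ as a nonnegative combination of the generators of one cone, and let $tg$ be the term with the largest coefficient. Then $t\ge c|\al-y|$. Moreover, for each facet normal $n$, the number $\langle n,tg\rangle$ lies between $0$ and $\langle n,\al-y\rangle$.

Put $q=\lceil\sqrt N\rceil$, and suppose that $t\ge2q$. Then $\al-qg$ and $y+qg$ lie in $NP$. The second derivative of $\log\Gamma(x+1)$ is at least $1/(Np+1)$ on $[0,Np]$. Applying this bound in each coordinate, we obtain
$$W(\al-qg)+W(y+qg)-W(\al)-W(y)\ge\frac{q(t-q)|g|^2}{Np+1}\ge c\,\frac{|\al-y|}{\sqrt N}.$$
Since $W(y+qg)\le W(y)$, it follows that $e^{W(\al)}e^{c|\al-y|/\sqrt N}\le e^{W(\al-qg)}$. Each lattice point arises as $\al-qg$ at most $\#\mathcal G$ times. The points $\al$ with $t<2q$ satisfy $|\al-y|\le C\sqrt N$. Hence $e^{c|\al-y|/\sqrt N}$ has bounded mean, and the lemma follows.
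\end{proof}

Lift a curve in $X$ horizontally to a curve of unit vectors $(e_\al)$. Along it we have $\mu_{NP}=\sum\al|e_\al|^2$, so that
$$\dot\mu_{NP}=2\operatorname{Re}\sum_\al(\al-\mu_{NP})\,\bar e_\al\dot e_\al.$$
The bound of Lemma~\ref{variance} extends to $X$ by continuity, and the Cauchy-Schwarz inequality gives $|\dot\mu_{NP}|\le C\sqrt N\,\|\dot e\|$. Thus $\mu_{NP}$ changes by at most $C\sqrt N\,\ell$ along the path that defines $T$. Part (i) now follows from Theorem~\ref{universal}.

For (ii), let $f=(f_1,\dots,f_m)$ be a system of $\mathrm{SU}(m+1)$ polynomials of degree $Np$. Deleting the monomials outside $NP$ gives a system $g$ with the law of the conditional ensemble. We use Fubini-Study norms and covariant derivatives. By \cite[Theorem~4.1(i)]{SZ2}, the variance of $f-g$ is $O(e^{-cN})$ on a compact neighborhood of $K$ in $\acal_P$. By Cauchy's estimates, with probability tending to $1$ we have $\|f-g\|_{\mathcal C^1}\le e^{-c'N}$ on a smaller neighborhood. With probability tending to $1$ we also have $\|f\|_{\mathcal C^2}\le N^B$ on $\CP^m$, for a constant $B$.

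Let $\sigma(z)$ be the least singular value of $\nabla f(z)$. At a fixed point, $f$ and $\nabla f$ are independent, and each has independent identically distributed Gaussian entries with variance bounded below. So
$$\PR\{|f(z)|+\sigma(z)\le C\eta\}=O(\eta^{2m+2}).$$
Take $\eta=N^{-mB-1}$ and sum over a net of mesh $\eta N^{-B}$. We find that $|f|+\sigma\ge\eta$ on all of $\CP^m$, with probability tending to $1$.

The inverse function theorem now puts the zeros of $f$ and of $g$ near $K$ in one-to-one correspondence, with corresponding zeros exponentially close to each other. Composing this correspondence with the bijection of Theorem~\ref{main}(iii) for $f$, and recalling that $\max R\le Cr_N$ with probability tending to $1$, we obtain (ii).\qed

\end{document}
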